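# Descent in algebraic K-theory without the nilpotence theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the descent theorem of Clausen, Mathew, Naumann and Noel, in its strongest form. The known proofs rest on May's nilpotence conjecture, and through it on the Devinatz–Hopkins–Smith nilpotence theorem. We assume neither. We use instead a count of $C_p$-orbits, the Steenrod action on lens spaces, and one Young symmetrizer. As a by-product, the same argument proves the nilpotence theorem.

## 1. The theorem, and what is new

Let $A$ be an $\mathbb E_\infty$-ring. An *$A$-linear category* is a $\mathrm{Perf}(A)$-module in small idempotent-complete stable ∞-categories. Let $\mathcal E$ be the $A$-linear category of cofiber sequences in $\mathrm{Perf}(A)$. Then $\mathcal E\otimes\mathcal X$ is the category of cofiber sequences in $\mathcal X$.

A functor $F$ from $A$-linear categories to a presentable stable ∞-category $\mathcal D$ is *additive* if $F(0)=0$ and the two outer terms of a cofiber sequence induce equivalences
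$$F(\mathcal E\otimes\mathcal X)\simeq F(\mathcal X)\oplus F(\mathcal X).$$
Examples are $K$, $\mathbb K$, $THH$, $TC$, and all the weakly additive invariants of [CMNN]. We write $F(B)$ for $F(\mathrm{Perf}(B))$.

A tower $\{X_s\}$ in $\mathcal D$ is *nilpotent* if, for some $c$, all the maps $X_{s+c}\to X_s$ are null. Nilpotent towers have limit zero. They form a thick subcategory, because the constants $c$ add in extensions. For a finite spectrum $V$, let $\mathcal T_V$ be the thick subcategory generated by the nilpotent towers and all towers $\{V\otimes X_s\}$.

**Theorem A** ([CMNN, main theorem of the introduction and Theorem 5.1]). *Let $B$ be an $\mathbb E_2$-algebra in $A$-modules that is perfect as an $A$-module. Suppose the image of $K_0(B)\to K_0(A)$ contains $N[A]$ for some $N\ge1$. For an additive functor $F$, put*
$$F^\bullet=F(B^{\otimes_A(\bullet+1)}),\qquad \Phi_s=\mathrm{fib}\big(F(A)\to\mathrm{Tot}_sF^\bullet\big).$$

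1. *Let $V$ be a finite spectrum with $V_{(p)}\neq0$ for all primes $p\mid N$. Then $\{\Phi_s\}\in\mathcal T_V$, and the fiber of $F(A)\to\mathrm{Tot}\,F^\bullet$ lies in the thick subcategory generated by $V\otimes\mathcal D$.*

2. *Let $L$ be $L_{T(n)}$, $L_{K(n)}$, $L_n^f$ or $L_n$, at any prime $\ell$ and any $n\ge0$. Then $\{L\Phi_s\}$ is nilpotent, and*
$$LF(A)\xrightarrow{\ \simeq\ }L\,\mathrm{Tot}\,F^\bullet\xrightarrow{\ \simeq\ }\mathrm{Tot}\,LF^\bullet .$$
*The spectral sequence of $LF^\bullet$ collapses at a finite page with a horizontal vanishing line.*

The integer $N$ exists whenever $K_0(B)\otimes\mathbb Q\to K_0(A)\otimes\mathbb Q$ is onto. In the language of [CMNN], part (1) says that the descent diagram is an $\varepsilon$-nilpotent limit diagram and that the comparison map is an $\varepsilon$-equivalence.

### Previous proofs

Clausen, Mathew, Naumann and Noel use noncommutative motives to reduce Theorem A to the following case of May's conjecture, which carries the difficulty.

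**Theorem B.** *Let $R$ be an $\mathbb E_\infty$-ring in which the prime $p$ is nilpotent. If $H\mathbb F_p\otimes R=0$, then $R=0$.*

The case $p=0$ in $\pi_0R$ is classical [BMMS, Ch. II]. I know of two proofs of the general case.

* Mathew, Naumann and Noel [MNN1], who credit the result to Hopkins, use the $\mathbb E_\infty$-structure on Lubin–Tate theory and the work of Strickland and Rezk on its power operations.
* Carmeli, Schlank and Yanovski [CSY] construct the required operation from chromatic Tate vanishing. Combined with [CMNN], this is the simplest earlier route to Theorem A known to me.

Both proofs show that $R$ is acyclic for every Morava K-theory. To conclude that $R=0$, both need the nilpotence theorem [DHS, HS]. The later descent theorems for group actions [CMNN2, BCSY] have different hypotheses and do not contain Theorem A.

### What is new

The new contribution is a direct proof of Theorem B (§2). It uses no nilpotence, thick subcategory or periodicity theorem, no Morava K- or E-theory, and no chromatic Tate vanishing. Beyond basic stable homotopy theory and categorical formalism, its inputs are Milnor's description of the Steenrod algebra and characteristic-zero facts about Young symmetrizers.

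The idea is to apply the Tate construction $R\mapsto R^{tC_p}$ repeatedly. If $R\neq 0$ and $p$ is nilpotent, an orbit count shows that the result is never zero. If $H\mathbb F_p\otimes R=0$, a comparison of lens spaces with their fixed points shows that it is eventually zero.

Section 3 deduces Theorem A. It keeps the Verdier quotient idea of [CMNN], but needs neither their category of motives nor their theory of $\varepsilon$-objects. No result of [CMNN] is used. Section 4 is not needed for Theorem A.

Several ideas are borrowed.

* The computation in Lemma 1 goes back to Nishida [Ni] and also drives [MNN1] and [CSY]. For the link between Tate vanishing and the transfer, see [CM].
* Lemma 2 adapts Thom's argument for splitting $MO$.
* The idempotents of Lemma 3 are a variant of Jeff Smith's [Ra, App. C].
* Kuhn and Lloyd [KL] applied Smith's idempotents to lens spaces of regular representations and their fixed points, measuring size with Morava K-theory. Proposition 4 is a version of their construction that needs no such theory.

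## 2. Proof of Theorem B

Fix $p$ and write $H=H\mathbb F_p$. Homology is reduced, with coefficients in $\mathbb F_p$. Pointed spaces are identified with their suspension spectra.

The Tate construction $(-)^{tC_p}$ is the cofiber of the norm $(-)_{hC_p}\to(-)^{hC_p}$. It is exact, vanishes on induced objects, and is lax symmetric monoidal [NS, §I.3]. Ring spectra always carry the trivial action.

**Lemma 1.** *If $R$ is a nonzero $\mathbb E_\infty$-ring in which $p$ is nilpotent, then so is $R^{tC_p}$.*

*Proof.* Since $R^{tC_p}$ is an $\mathbb E_\infty$-$R$-algebra, we need only show that it is nonzero. Let $n=p^k$, with $k\ge1$, be the additive order of $1\in\pi_0R$.

The power operation $P\colon\pi_0R\to\pi_0R^{hC_p}$ sends $x$ to the equivariant composite
$$S=S^{\otimes p}\xrightarrow{x^{\otimes p}}R^{\otimes p}\to R.$$
Write $n$ as the diagonal followed by the fold map, $S\to S^{\oplus n}\to S$. The $p$th tensor power of $S^{\oplus n}$ is the sum of spheres indexed by the $C_p$-set $\{1,\dots,n\}^p$. This set has $n$ fixed points and $(n^p-n)/p$ free orbits. Therefore
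$$0=P(0)=P(n)=n+\frac{n^p-n}{p}\,\mathrm{tr}(1)=\frac{n^p-n}{p}\,\mathrm{tr}(1),$$
where $\mathrm{tr}$ is the transfer $R\to R_{hC_p}\to R^{hC_p}$.

The first of these two maps is split injective, because the action is trivial. If $R^{tC_p}=0$, the second is an equivalence, so $\mathrm{tr}(1)$ has order $p^k$. But $(n^p-n)/p$ has $p$-adic valuation $k-1$, a contradiction. ∎

Let $\Lambda_q=S^{2q-1}/\mu_p$ be the standard lens space, and put
$$Z_{q,b}=(\Lambda_q\wedge\mathbb{CP}^{q-1})^{\wedge b}\qquad(q\ge2).$$
Its bottom cell $g\colon S^{3b}\to Z_{q,b}$ is nonzero in homology.

The next lemma uses these classical facts about the Steenrod algebra $\mathcal A$.

* The dual $\mathcal A_*$ is generated as an algebra by the images in homology of the generating classes $\Sigma^{-1}B\mu_p\to H$ and $\Sigma^{-2}\mathbb{CP}^\infty\to H$. Also, $\mathcal A$ is an increasing union of finite Hopf subalgebras [Mi].
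* Over a finite connected Hopf algebra, free modules are injective, and the tensor product of a free module with any module is free [Ma, Ch. 12].

**Lemma 2.** *Let $f\colon S\to Y$ be a map of spectra that is zero in $H_0(Y)$. Then $g\otimes f\colon S^{3b}\to Z_{q,b}\otimes Y$ is null for some even $b>0$ and all large $q$.*

*Proof.* By compactness of $S$, the class $f$ already vanishes in $H^{(d)}\otimes Y$ for some skeleton $H^{(d)}$ with $d\ge1$. Let
$$X=\Sigma^{-3}(B\mu_p\wedge\mathbb{CP}^\infty),$$
and let $u$ generate $H^0(X)$. It suffices to factor the bottom cell $S\to X^{\otimes b}$ through $S\to H^{(d)}$. Indeed, $f$ then vanishes in $X^{\otimes b}\otimes Y$, and $X^{\otimes b}=\mathrm{colim}_q\,\Sigma^{-3b}Z_{q,b}$.

Choose a finite Hopf subalgebra $\Gamma\subset\mathcal A$ that equals $\mathcal A$ in degrees $\le d$. Choose an even $c$ at least as large as the top degree of $\Gamma$.

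The map $H_*(X^{\otimes c})\to\mathcal A_*$ induced by $u^{\otimes c}$ hits every product of at most $c$ generators, so it is onto in degrees $\le c$. Dually, $\Gamma$ acts freely on $u^{\otimes c}$. Hence, as $\Gamma$-modules,
$$H^*(X^{\otimes c})=\Gamma\oplus Q,\qquad Q\text{ concentrated in degrees}\ge1.$$
For $b=c(d+1)$ it follows that
$$H^*(X^{\otimes b})=(\text{free})\oplus Q^{\otimes(d+1)},$$
and the last summand lies in degrees $>d$.

The free generators of degree $\le d$ define a map $X^{\otimes b}\to J$ to a finite sum of shifts of $H$. This map is a cohomology isomorphism in degrees $\le d$. Both spectra are connective, $p$-local and of finite type, so its cofiber is $d$-connected.

Since $J$ is an $H$-module, the composite $S\to X^{\otimes b}\to J$ extends over $H$. The restriction $H^{(d)}\to J$ lifts to $X^{\otimes b}$. This lift extends the bottom cell, because $\pi_0X^{\otimes b}\to\pi_0J$ is injective. ∎

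Let $\mathbb Z_{(p)}^{r|s}$ be the free module on $r$ even and $s$ odd generators. The symmetric group $\Sigma_m$ acts on its $m$th tensor power with Koszul signs. We use two facts about a Young diagram $\lambda$ with $m$ boxes.

* Its Young symmetrizer $c_\lambda\in\mathbb Z[\Sigma_m]$ satisfies $c_\lambda^2=h_\lambda c_\lambda$, where $h_\lambda$ is the product of the hook lengths [FH, 4.12 and 4.26].
* The element $c_\lambda$ kills $(\mathbb Q^{r|s})^{\otimes m}$ if and only if $\lambda$ has a box in row $r+1$ and column $s+1$ ([BR]; [De, Cor. 1.9]).

**Lemma 3.** *For $r\ge1$ and $s\ge0$, there are $m\geq 1$ and an idempotent $e\in\mathbb Z_{(p)}[\Sigma_m]$ that is zero on $(\mathbb Z_{(p)}^{r-1|s})^{\otimes m}$ and nonzero on $(\mathbb Z_{(p)}^{r|s})^{\otimes m}$.*

*Proof.* Let $\lambda$ consist of the boxes in row $i\ge1$ and column $j\ge1$ with
$$(p-1)i+j\le(p-1)r+s+1.$$
It contains $(r,s+1)$ but not $(r+1,s+1)$. A box with arm length $(p-1)x+y$, where $0\le y\le p-2$, has leg length $x$. Its hook length $px+y+1$ is therefore prime to $p$. Take $e=c_\lambda/h_\lambda$. ∎

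For a spectrum $Z$, write $eZ^{\otimes m}$ for the summand of $(Z^{\otimes m})_{(p)}$ cut out by $e$.

**Proposition 4.** *Let $f\colon S\to Y$ be zero in $H_0(Y)$. There are a group $G=(C_p)^t$, a finite pointed $G$-CW complex $Z$, and an idempotent $e\in\mathbb Z_{(p)}[\Sigma_m]$ such that:*

* *(a) $W=eZ^{\otimes m}$ is nonzero, and the map $W\otimes f^{\otimes m}$ is null;*
* *(b) $e(Z^G)^{\otimes m}$ is a nonzero sum of $p$-local spheres.*

*Proof.* Take $Z=Z_{q,b}$ from Lemma 2, with $q=p^t$. Let $G$ act on $\mathbb C^q$ through its $q$ distinct characters, which all take values in $\mu_p$. Then $\Lambda_q$ and $\mathbb{CP}^{q-1}$ are closed smooth $G$-manifolds, hence finite $G$-CW complexes. Their fixed sets are the $q$ coordinate circles and the $q$ coordinate points. We choose the base points in the first coordinate. In particular, $Z^G$ is stably a sum of spheres.

Say that a spectrum has *size* $(r|s)$ if its even and odd homology have total dimensions $r$ and $s$. Both $\Lambda_q$ and its fixed set have size $(q-1|q)$. Both $\mathbb{CP}^{q-1}$ and its fixed set have size $(q-1|0)$. So $Z$ and $Z^G$ have the same size $(r|s)$. Since $b$ is even, $\bar Z=Z/S^{3b}$ has size $(r-1|s)$.

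Choose $e$ by Lemma 3. The Künneth formula gives (b) and $W\ne0$. It also shows that the finite $p$-local spectrum $e\bar Z^{\otimes m}$ has no homology, so $e\bar Z^{\otimes m}=0$.

Because $g\otimes f$ is null, the map $Z\otimes f\colon Z\to Z\otimes Y$ factors through $\bar Z$. Hence $Z^{\otimes m}\otimes f^{\otimes m}$ factors through the projection $Z^{\otimes m}\to\bar Z^{\otimes m}$. This projection commutes with $\Sigma_m$, so after localization at $p$ its restriction to $W$ factors through $e\bar Z^{\otimes m}=0$. This proves (a). ∎

**Proof of Theorem B.** Suppose $R\ne0$. Put $R_0=R$ and $R_{i+1}=R_i^{tC_p}$. By Lemma 1, every $R_i$ is nonzero and $p$-local.

Since $H\otimes R=0$, Proposition 4 applies to the unit $f\colon S\to R$. Choose subgroups $1=G_0<\dots<G_t=G$ with successive quotients $C_p$. We claim that
$$R_i\otimes e(Z^{G_i})^{\otimes m}=0\qquad(0\le i\le t).\tag{$*$}$$

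For $i=0$, compose the null map $W\otimes f^{\otimes m}$ with the multiplication $R^{\otimes m}\to R$. This shows that $W\otimes f$ is null. The identity of $W\otimes R$ factors through $W\otimes f\otimes R$, so $W\otimes R=0$.

For the inductive step, let $M=(Z^{G_i})^{\wedge m}$. The group $C_p=G_{i+1}/G_i$ acts on $M$, and this action commutes with $\Sigma_m$. The complex $M^{C_p}$ is finite, and $M$ is obtained from it by attaching finitely many free cells. Hence
$$R_i^{tC_p}\otimes M^{C_p}\xrightarrow{\ \simeq\ }(R_i\otimes M^{C_p})^{tC_p}\xrightarrow{\ \simeq\ }(R_i\otimes M)^{tC_p},$$
compatibly with $\Sigma_m$.

Statement $(*)$ for $i$ says that the $C_p$-equivariant endomorphism $1-e$ of $R_i\otimes M$ is an equivalence. It therefore induces an equivalence on the Tate construction, which is $R_{i+1}\otimes(Z^{G_{i+1}})^{\otimes m}$. This is $(*)$ for $i+1$.

For $i=t$, statement $(*)$ and Proposition 4(b) give $R_t=0$, a contradiction. ∎

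## 3. Proof of Theorem A

We use three formal facts.

* **Stable envelopes.** A small symmetric monoidal ∞-category $\mathcal M$ has a symmetric monoidal functor $[-]$ to the stable category $\mathcal C$ of compact spectral presheaves on $\mathcal M$. Its image generates $\mathcal C$ as a thick subcategory. Every functor $\mathcal M\to\mathcal D$ extends to an exact functor $\mathcal C\to\mathcal D$ [HA, §§4.8.1–4.8.2].
* **Verdier quotients.** The quotient of $\mathcal C$ by a thick tensor ideal is a stable symmetric monoidal ∞-category. Exactly the objects of the ideal become zero [NS, I.3.3 and I.3.6].
* **Adams towers.** For an algebra $\mathsf B$ in $\mathcal C$, put $I=\mathrm{fib}(\mathbf 1\to\mathsf B)$. The fibers of the maps $\mathbf 1\to\mathrm{Tot}_s\mathsf B^{\otimes(\bullet+1)}$ form the tower $\{I^{\otimes(s+1)}\}$ [MNN2, Prop. 2.14].

### Part (1)

Let $\mathcal M$ be the full subcategory of $A$-linear categories on the finite tensor products of $\mathrm{Perf}(A)$, $0$, $\mathcal E$ and $\mathrm{Perf}(B)$. Only the restriction of $F$ to $\mathcal M$ will matter. So, as in [CMNN], $F$ need only be defined on $\kappa$-compact categories, where $\mathrm{Perf}(B)$ is $\kappa$-compact.

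Extend $F$ to the stable envelope $\mathcal C$. The functor $\mathrm{Perf}$ on $A$-algebras is symmetric monoidal [HA, §4.8.5], so $\mathsf B=[\mathrm{Perf}(B)]$ is an algebra in $\mathcal C$. Define an exact functor from $\mathcal C$ to towers by
$$\Phi(X)=\{F(X\otimes I^{\otimes(s+1)})\}_s .$$
Then $\Phi(\mathbf 1)$ is the tower in the theorem. Consider the thick tensor ideal
$$\mathcal I=\{X\in\mathcal C:\ \Phi(X\otimes Y)\in\mathcal T_V\text{ for all }Y\in\mathcal C\}.$$
It contains the following objects.

* It contains $V\otimes\mathbf 1$, by the definition of $\mathcal T_V$.
* It contains $\mathsf B$. Multiplication splits $\mathsf B\to\mathsf B\otimes\mathsf B$, so $\mathsf B\otimes I\to\mathsf B$ is null. Thus $\Phi(\mathsf B\otimes Y)$ has null transition maps.
* It contains $[0]$ and the fiber of the outer-terms map $[\mathcal E]\to\mathbf 1\oplus\mathbf 1$. For either of these objects $X$, additivity says that $F(X\otimes-)$ vanishes on the generators of $\mathcal C$, hence on all of $\mathcal C$.

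Let $R$ be the $\mathbb E_\infty$-ring of endomorphisms of the unit of $\mathcal C/\mathcal I$. Then $V\otimes R=0$.

*We show that $N=0$ in $\pi_0R$.* A perfect $A$-module $M$ gives an endofunctor $M\otimes_A-$ of $\mathrm{Perf}(A)$, and so a class $\langle M\rangle\in\pi_0R$. We have $\langle A\rangle=1$ and $\langle0\rangle=0$.

A cofiber sequence $M'\to M\to M''$ gives a map $\mathbf 1\to[\mathcal E]\simeq\mathbf 1\oplus\mathbf 1$ in $\mathcal C/\mathcal I$, with components $\langle M'\rangle$ and $\langle M''\rangle$. Composing with the middle-term map $[\mathcal E]\to\mathbf 1$ gives
$$\langle M\rangle=\alpha\langle M'\rangle+\beta\langle M''\rangle,$$
with $\alpha,\beta$ independent of the sequence. The sequences $A=A\to0$ and $0\to A=A$ show that $\alpha=\beta=1$.

Thus $\langle-\rangle$ is a homomorphism $K_0(A)\to\pi_0R$. If $M$ is restricted from a perfect $B$-module, then $\langle M\rangle$ factors through $\mathsf B$ and is zero. Hence $N=0$ in $\pi_0R$.

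*Conclusion.* For $p\mid N$, the spectrum $H\mathbb F_p\otimes V$ is a nonzero sum of shifts of $H\mathbb F_p$. So $V\otimes R=0$ gives $H\mathbb F_p\otimes R=0$, and Theorem B gives $R_{(p)}=0$. For $p\nmid N$ we have $R_{(p)}=0$ because $N=0$.

Therefore $R=0$. This means that $\mathbf 1\in\mathcal I$, so $\Phi(\mathbf 1)\in\mathcal T_V$. The assertion about the fiber follows by applying the exact functor $\lim$. ∎

### Part (2)

The functor $L$ is exact and takes $\ell$-local values. The only other property we need is the standard one that $L$ kills $V_\ell\otimes\mathcal D$ for some nonzero finite $\ell$-torsion spectrum $V_\ell$.

This property does not require the nilpotence theorem either. For $L_n^f$ it holds by definition. In the other cases take $V_\ell=W/\ell$, with $W$ from Proposition 4(a) at the prime $\ell$, and choose $f$ as follows.

* For $K(n)$, $E_n$ or $T(0)=H\mathbb Q$, let $f$ be the unit. Then $W$ is acyclic for that ring, as in the case $i=0$ of $(*)$.
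* For the telescope $T(n)$ of a positive-degree self-map $v$ of a finite complex, let $f$ be adjoint to a high power of $v$. It is zero in homology for degree reasons. Then $W\otimes v$ is nilpotent, so $W\otimes T(n)=0$.

Now apply part (1) to
$$V=V_\ell\oplus\bigoplus_{p\mid N,\ p\ne\ell}S/p .$$
Since $L$ kills $V\otimes\mathcal D$, the tower $\{L\Phi_s\}$ is nilpotent and $L\lim\Phi_s=0$. This gives both equivalences.

The spectral sequence is that of the filtration $D_s=LF(I^{\otimes s})$, $s\ge0$, with $E_1^s=\pi_*(D_s/D_{s+1})$. Choose $c$ such that all the maps $D_{s+c}\to D_s$ are null.

If a class survives to $E_{c+1}^s$, its boundary lies in the image of $\pi_*D_{s+1+c}\to\pi_*D_{s+1}$, which is zero. So the class is a permanent cycle and lifts to $\pi_*D_s$. If $s\ge c$, the lift dies in $\pi_*D_{s-c}$, so the class is zero in $E_{c+1}^s$. Hence $E_{c+1}=E_\infty$, and $E_{c+1}^s=0$ for $s\ge c$. ∎

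This completes the proof of Theorem A.

## 4. A by-product: the nilpotence theorem

Since §2 does not use the nilpotence theorem, the usual order of deduction can be reversed.

**Corollary C** (Devinatz–Hopkins–Smith [DHS]). *If $f\colon S\to Y$ is zero in $MU_0(Y)$, then $f^{\otimes k}$ is null for large $k$.*

*Proof.* The annihilators in $\mathbb Z$ of the classes $f^{\otimes k}$ increase with $k$. So it suffices to work $p$-locally for each $p$. There $f$ is zero in $BP_0(Y)$.

Repeat the proof of Lemma 2 with $X=\Sigma^{-2}\mathbb{CP}^\infty_{(p)}$. Use skeleta of $BP$ in place of those of $H$, and take $J$ to be a sum of shifts of $BP$. Replace $\mathcal A$ by its quotient Hopf algebra $H^*(BP)$, the quotient by the two-sided ideal generated by the Bockstein. The dual of this Hopf algebra is generated by the classes coming from $\mathbb{CP}^\infty$.

The one additional point is that the chosen generators of $H^*(X^{\otimes b})$ must lift to $BP$-cohomology. They do, because $X^{\otimes b}$ has only even cells. We obtain $Z=(\mathbb{CP}^{q-1})^{\wedge b}$ whose bottom cell $g$ satisfies $g\otimes f=0$.

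The proof of Proposition 4(a) now gives a nonzero summand $W=eZ^{\otimes m}$ with $W\otimes f^{\otimes m}=0$. This time the $\mathbb Z_{(p)}$-homology of $W$ is free.

The finite $p$-local spectra $W'$ such that $W'\otimes f^{\otimes k}=0$ for some $k$ form a thick tensor ideal $\mathcal J$, since the exponents add in extensions. Let $R$ be the $\mathbb E_\infty$-ring of endomorphisms of the unit in the quotient of finite $p$-local spectra by $\mathcal J$.

Then $W\otimes R=0$, so $H\mathbb Q\otimes R=0$ and $H\mathbb F_p\otimes R=0$. The first equation says that $p$ is nilpotent in $R$. By Theorem B, $R=0$. Hence $S_{(p)}\in\mathcal J$, as required. ∎

## References

* [BCSY] S. Ben-Moshe, S. Carmeli, T. Schlank, L. Yanovski, *Descent and cyclotomic redshift for chromatically localized algebraic K-theory*, arXiv:2309.07123.
* [BMMS] R. Bruner, J. P. May, J. McClure, M. Steinberger, *$H_\infty$ ring spectra and their applications*, Lecture Notes in Math. 1176, 1986.
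* [BR] A. Berele, A. Regev, *Hook Young diagrams with applications to combinatorics and to representations of Lie superalgebras*, Adv. Math. 64 (1987).
* [CM] D. Clausen, A. Mathew, *A short proof of telescopic Tate vanishing*, Proc. Amer. Math. Soc. 145 (2017).
* [CMNN] D. Clausen, A. Mathew, N. Naumann, J. Noel, *Descent in algebraic K-theory and a conjecture of Ausoni–Rognes*, J. Eur. Math. Soc. 22 (2020); arXiv:1606.03328.
* [CMNN2] D. Clausen, A. Mathew, N. Naumann, J. Noel, *Descent and vanishing in chromatic algebraic K-theory via group actions*, arXiv:2011.08233.
* [CSY] S. Carmeli, T. Schlank, L. Yanovski, *Ambidexterity in chromatic homotopy theory*, Invent. Math. 228 (2022); arXiv:1811.02057.
* [De] P. Deligne, *Catégories tensorielles*, Mosc. Math. J. 2 (2002).
* [DHS] E. Devinatz, M. Hopkins, J. Smith, *Nilpotence and stable homotopy theory I*, Ann. of Math. 128 (1988).
* [FH] W. Fulton, J. Harris, *Representation theory*, Graduate Texts in Math. 129, 1991.
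* [HA] J. Lurie, *Higher Algebra*, 2017.
* [HS] M. Hopkins, J. Smith, *Nilpotence and stable homotopy theory II*, Ann. of Math. 148 (1998).
* [KL] N. Kuhn, C. Lloyd, *Chromatic fixed point theory and the Balmer spectrum for extraspecial 2-groups*, arXiv:2008.00330.
* [Ma] H. Margolis, *Spectra and the Steenrod algebra*, North-Holland, 1983.
* [Mi] J. Milnor, *The Steenrod algebra and its dual*, Ann. of Math. 67 (1958).
* [MNN1] A. Mathew, N. Naumann, J. Noel, *On a nilpotence conjecture of J. P. May*, J. Topol. 8 (2015).
* [MNN2] A. Mathew, N. Naumann, J. Noel, *Nilpotence and descent in equivariant stable homotopy theory*, Adv. Math. 305 (2017).
* [Ni] G. Nishida, *The nilpotency of elements of the stable homotopy groups of spheres*, J. Math. Soc. Japan 25 (1973).
* [NS] T. Nikolaus, P. Scholze, *On topological cyclic homology*, Acta Math. 221 (2018).
* [Ra] D. Ravenel, *Nilpotence and periodicity in stable homotopy theory*, Ann. of Math. Studies 128, 1992.
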